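\documentclass[12pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{{\bf R}}
\newcommand{\C}{{\bf C}}
\newcommand{\GR}{{\cal G}}
\title{Every Knot Can Vanish under the Curve Shortening Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We construct singularities of the curve shortening flow in $\R^n$ with any number of mutually tangent sheets, joined in succession by Grim Reapers. The Taylor expansion of each sheet can be prescribed to any finite order, provided that consecutive expansions differ. As a consequence, every knot and link type in $\R^3$ has a representative which stays embedded under the flow and shrinks to a point. We also prove a converse. If a closed curve shrinks to a point at a power rate, and flattens onto a line faster than the inner loop of a cardioid does, then its asymptotics are among those we construct. No symmetry or convexity is assumed.
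\end{abstract}

\section{Introduction}

A smooth family $\gamma:S^1\times[t_0,T)\to\R^n$ of closed immersed curves moves by the {\it curve shortening flow\/} if
$$\frac{\partial\gamma}{\partial t}=\frac{\partial^2\gamma}{\partial s^2},$$
where $s$ is arc length. We write $\gamma(t)$ for the curve at time $t$ and $\kappa=|\gamma_{ss}|$ for its curvature. The curvature becomes unbounded in finite time, and we shift time so that this happens at $T=0$.

By the theorems of M. Gage and R. Hamilton \cite{GH} and M. Grayson \cite{G1}, an embedded plane curve ends as a round point. An immersed plane curve may instead shrink homothetically \cite{AL}, or it may form a {\it Type II\/} singularity, where $|t|\kappa^2$ is unbounded. In the last case a suitable sequence of magnifications converges to the {\it Grim Reaper}, a convex curve which moves by translation. This is due to S. Angenent \cite{A2} for locally convex curves and to S. Altschuler \cite{Alt} for general curves, including space curves. The Grim Reaper describes a tiny arc only. It does not tell us how the rest of the curve is arranged.

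Two arrangements have been studied closely. S. Angenent and J. Vel\'azquez \cite{AV1} showed that the inner loop of a symmetric cardioid collapses with curvature of order $(\log\log(1/|t|)/|t|)^{1/2}$. Grayson \cite{G2} studied the figure-eight, and M. Coiculescu and R. Schwartz \cite{CS} proved that a class of symmetric figure-eights, stretched to fill a square, converge to a bowtie. Recently S. Angenent, N. Sesum and Q. Sun \cite{ASS} proved Grayson's conjecture that every figure-eight with lobes of equal area shrinks to a point.

Angenent and his coauthors ask in \cite{ADD} which other plane curves can shrink to a point, and which tangles can disappear into a singularity. They suggest that the problem resembles the classification of knots. They find chains of $3$ and $4$ loops which shrink to a point, conjecture that chains of every length do, and predict the shape of these chains by a formal calculation. In space, Sun \cite{S} recently found a curve which stays embedded and shrinks to a point with a Type II singularity, against a conjecture recorded in \cite{Kh}.

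We will show that in space the comparison with knot theory is literally true.

\begin{theorem}[Knot]\label{knot}
Every knot type in $\R^3$ contains a smooth curve which remains embedded under the curve shortening flow until it shrinks to a point. The same holds for links, with all components reaching the same point at the same time.
\end{theorem}

This follows from a general existence theorem, valid for all $n\geq2$. Write points of $\R^n$ as $(x,y)$ with $x\in\R$ and $y=(y_1,\dots,y_{n-1})$, and put
$$\rho=\sqrt{x^2+|t|}.$$
We normalize the Grim Reaper as
$$\GR=\{x=\log\sin y_1,\quad 0<y_1<\pi,\quad y_2=\dots=y_{n-1}=0\}.$$

\noindent{\bf Definition:\/} A {\it pattern\/} is a cyclic list $p_1,\dots,p_m$ of formal power series in $x$ with coefficients in $\R^{n-1}$, such that
\begin{itemize}
\item $m$ is even;
\item no $p_j$ has a constant or a linear term;
\item $p_{j+1}\neq p_j$ for each $j$.
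\end{itemize}
We write $a_jx^{k_j}$ for the leading term of $p_{j+1}-p_j$. Thus $a_j\neq0$ and $k_j\geq2$.

\medskip
Let $\sigma_j=(-1)^j$. We call a flow a {\it zigzag\/} if at each time $x$ has exactly $m$ critical points on the curve, all nondegenerate, and their values in cyclic order are $\sigma_jX_j(t)$ with $X_j(t)>0$. These points are the {\it tips}. The arc from tip $j-1$ to tip $j$ is a graph $y=u_j(x,t)$, which we call {\it sheet\/} $j$. By the maximum principle each $X_j$ decreases.

For each $N$ there is an analytic graphical flow $y=U_j(x,t)$, defined near $(0,0)$, such that $U_j(x,0)$ agrees with $p_j$ through degree $N$. It is unique up to $O(\rho^{N+1})$. See Lemma \ref{model}. The expected distance between the two sheets which meet at tip $j$ is
$$W_j(t)=|a_j|X_j(t)^{k_j}.$$

\noindent{\bf Definition:\/} Let $N\geq\max k_j$. A flow {\it follows the pattern to order $N$\/} if it is a zigzag for $t$ near $0$ and the following hold as $t\to0$.
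\begin{itemize}
\item The tips satisfy
\begin{equation}\label{TIP}
X_j(t)=(1+o(1))\,\ell_j|t|^{1/(k_j+1)},\qquad
\ell_j=\Big(\frac{(k_j+1)\pi}{|a_j|}\Big)^{1/(k_j+1)}.
\end{equation}
\item There are $C,c>0$ such that, on the whole of sheet $j$,
\begin{equation}\label{SHEET}
|u_j-U_j|\leq C\rho^{N+1/2}+C|x|^{k_i}\exp\Big(-c\,\frac{X_i-|x|}{W_i}\Big).
\end{equation}
Here $i\in\{j-1,j\}$ is chosen so that $\sigma_ix\geq0$.
\item The arc around tip $j$, magnified by $\pi/W_j$, converges smoothly on compact sets to a copy of $\GR$. Its axis is parallel to the $x$-axis and its plane is parallel to $a_j$. The exact normalization is in \S4.1.
\end{itemize}
Such a flow shrinks to the origin. Here is our main result.

\begin{theorem}[Realization]\label{real}
For every pattern and every $N\geq\max k_j$ there is a smooth closed curve in $\R^n$ whose flow follows the pattern to order $N$.
\end{theorem}

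In \S6.4 we produce the same kind of singularity on a curve which does not shrink to a point. There the number of sheets may also be odd.

We next show that patterns account for all curves which shrink and flatten quickly enough.

\begin{theorem}[Classification]\label{class}
Suppose that a closed curve in $\R^n$ shrinks to the origin at time $0$, and that for some $\delta>0$
\begin{equation}\label{FLAT}
{\rm diam}\,\gamma(t)=O(|t|^\delta),\qquad
\max_{\gamma(t)}\frac{|y|}{\rho}=o\Big(\frac1{\log\log(1/|t|)}\Big).
\end{equation}
Then there is a pattern which the flow follows to all orders.
\end{theorem}

Conversely, a flow which follows a pattern has $|y|\leq C\rho^2$ and satisfies Equation \ref{FLAT}. The quantity $1/\log\log(1/|t|)$ is the order of the aspect ratio of the loop in \cite{AV1}. We do not classify the singularities which violate Equation \ref{FLAT}, so the questions in \cite{ADD} remain open for those.

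The simplest patterns give a large family of bowties.

\begin{corollary}[Bowtie]\label{bow}
Suppose that $\gamma$ follows a pattern, and let $k=\max k_j$. Then $|t|^{k/(k+1)}\max\kappa$ has a finite positive limit. If $p_j=b_jx^k$ for all $j$, then the image of $\gamma(t)$ under
$$(x,y)\mapsto\big(|t|^{-1/(k+1)}x,\ |t|^{-k/(k+1)}y\big)$$
converges in the Hausdorff metric. The limit consists of the graphs $y=b_jx^k$, with $x$ between $\sigma_{j-1}\ell_{j-1}$ and $\sigma_j\ell_j$, and the segments joining the end of each graph to the beginning of the next.
\end{corollary}

The planar pattern $(-x^k,x^k)$ gives the vanishing chain of $k+1$ loops conjectured in \cite{ADD}, with the shape predicted there. See \S8.1.

Here is the plan of the proof of the Realization Theorem. We join the flows $U_j$ by Grim Reapers at a time $t_0$ close to $0$. The resulting curve has finitely many unstable parameters: the positions of the tips, and the first few Hermite coefficients of each sheet. A degree argument chooses these so that they never grow. This way of matching Hermite polynomials to a translating soliton was used by Angenent and Vel\'azquez for degenerate neckpinches \cite{AV2}. For two symmetric sheets the formal picture is in \cite{ADD}. Ancient solutions built from several Grim Reapers appear in \cite{AY}.

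The difficulty is to control the tips, since space curves obey no avoidance principle and our curves are not convex. We use the fact that the coordinates solve the heat equation on the moving curve. Near a tip, every bounded solution of that equation turns out to be almost an affine function of one coordinate. We then construct a bounded solution whose derivative dominates $\kappa$. So the curvature cannot concentrate, and we obtain a smooth planar limit. On the limit the tangent angle is also an affine function of the coordinate, and this characterizes the Grim Reaper. The last step follows an idea of J. Lotay, F. Schulze and G. Sz\'ekelyhidi \cite{LSS}, who recognize Lagrangian translators by a linear relation between height and angle.

In \S2 we collect facts about graphs. In \S3 we prove three barrier estimates. In \S4 we prove the convergence of the tips. In \S5 we analyze the sheets near the origin. The Realization, Classification and Knot Theorems are proved in \S6, \S7 and \S8.

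\section{Graphs}

\subsection{Evolution Equations}

The letters $C$ and $c$ denote positive constants which may change from line to line. We use the standard local estimates for linear parabolic equations, both in the interior and up to the initial time. See \cite{L}.

Let $\Box=\partial_t-\partial_s^2$. A function $\phi$ on the moving curve is {\it caloric\/} if $\Box\phi=0$. The coordinates $x$ and $y$ are caloric, and so is the tangent angle of a plane curve. We also have
\begin{equation}\label{EVOL}
\partial_t\,ds=-\kappa^2ds,\qquad \Box\gamma_s=\kappa^2\gamma_s,\qquad
\Box\kappa\leq\kappa^3\ \text{ where }\kappa>0.
\end{equation}
See \cite{Alt}. For a function $f(x,t)$ the chain rule gives
\begin{equation}\label{CHAIN}
\Box f=f_t-x_s^2f_{xx}.
\end{equation}
Hence a graph $y=u(x,t)$ moves by the flow when
\begin{equation}\label{GRAPH}
u_t=q\,u_{xx},\qquad q=\frac1{1+|u_x|^2},
\end{equation}
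and caloric functions on the graph satisfy $\phi_t=q\,\phi_{xx}$.

\subsection{The Gradient Estimate}

Let $Q_r=[x_1-r,x_1+r]\times[t_1-r^2,t_1]$. We call this a {\it cylinder\/} of radius $r$. The next proof is a version of N. Korevaar's argument \cite{Ko}.

\begin{lemma}[Gradient]\label{grad}
Suppose that $u$ solves Equation \ref{GRAPH} on $Q_r$ and stays within $\epsilon r$ of a constant, where $\epsilon\leq1/8$. Then $|\partial_x^lu|\leq C_l\,\epsilon r^{1-l}$ on $Q_{r/4}$ for all $l\geq1$.

If the solution only begins at a time $t_0>t_1-r^2$, and $|\partial_x^lu|\leq\epsilon r^{1-l}$ at that time for $1\leq l\leq4$, then the conclusion holds for $l\leq3$ and $t\geq t_0$.
\end{lemma}

\begin{proof}
Normalize so that $r=1$, $(x_1,t_1)=(0,0)$, the constant is $0$, and $x_s>0$. Put
$$\eta=\tfrac34+t-x^2+4|y|^2.$$
Then $\eta<1$ and $\Box\eta=10x_s^2-7$. In both cases $2x_s>\eta$ on the parabolic boundary. At a first point where $2x_s=\eta$ we would have $x_s<1/2$, and so $\Box(2x_s-\eta)>0$. This is impossible. Hence $x_s\geq1/8$ on $Q_{1/2}$.

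Each component of $u_x$ now solves the uniformly parabolic equation $w_t=(qw_x)_x$. The De Giorgi--Nash estimate bounds $u_x$, and hence $q$, in a H\"older norm. The Schauder estimates give the rest.
\end{proof}

\subsection{Models}

A {\it model\/} is an analytic solution $U$ of Equation \ref{GRAPH}, defined near $(0,0)$, with $U(0,0)=U_x(0,0)=0$. Thus $U=O(\rho^2)$. Let $h_l(x,t)$ be the polynomial solution of $h_t=h_{xx}$ with $h_l(x,0)=x^l$. For instance
$$h_2=x^2+2t,\qquad h_3=x^3+6xt.$$
For fixed $t<0$ these are the Hermite polynomials, orthogonal for the weight $e^{-x^2/4|t|}$.

\begin{lemma}[Model]\label{model}
Let $p$ be a formal series without constant or linear term. For each $N$ there is a model $U$ such that $U(x,0)$ agrees with $p$ through degree $N$. If two models satisfy $\tilde U-U=ax^k+O(x^{k+1})$ at $t=0$, where $a$ may vanish, then
\begin{equation}\label{DIFF}
\tilde U-U=a\,h_k+O(\rho^{k+1}).
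\end{equation}
\end{lemma}

\begin{proof}
Equation \ref{GRAPH} has a formal power series solution with the value $p$ at $t=0$. Truncate its Cauchy data on the line $x=0$ after degree $N$ in $t$. Solve $U_{xx}=(1+|U_x|^2)U_t$ with the truncated data by the Cauchy--Kovalevskaya Theorem. The coefficient of $x^l$ in $U(x,0)$ depends only on the Cauchy data through degree $l/2$. This proves the first claim.

The difference $w=\tilde U-U$ solves $w_t=qw_{xx}+Bw_x$, where $q$ and the matrix $B$ are analytic and $q(0,0)=1$. Give $x$ weight $1$ and $t$ weight $2$. The part of $w$ of lowest weight solves the heat equation, so it is a vector multiple of some $h_l$. Setting $t=0$ gives Equation \ref{DIFF}.
\end{proof}

Given a model $U$, we measure the distance from a moving curve to it by
$$Y=y-U(x,t).$$
We always work so close to $(0,0)$ that $|U_x|\leq1$. By Equation \ref{CHAIN},
$$\Box Y=\frac{|x_sU_x|^2-|y_s|^2}{1+|U_x|^2}\,U_{xx}.$$
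Since $Y_s=y_s-x_sU_x$, we get $|\Box Y|\leq C|Y_s|$. Therefore
\begin{equation}\label{SUB}
\Box|Y|^2\leq-|Y_s|^2+C_U|Y|^2,
\end{equation}
where $C_U$ depends only on the model. This holds whether or not the curve is a graph.

\section{Fingers}

In this section we fix a model $U$ and real numbers $1<k\leq\nu$, and we put $R=14\nu$. A {\it finger\/} is a continuous family of subarcs of a flow, for $t_0\leq t\leq t_1<0$, with these properties. Both ends lie on $x=R\sqrt{|t|}$. The function $x$ has just one critical point on the arc, a nondegenerate maximum, and its value there is $X(t)\geq2R\sqrt{|t|}$. So a finger consists of two sheets and a tip. Fingers which point to the left are treated by reflection.

The lemmas below concern {\it small\/} fingers. This means that $X(t_0)$ is below a threshold which depends only on $U,k,\nu$ and on the constants $C_1,\mu_0$ when these appear. No constant depends on $t_0$ or $t_1$.

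\subsection{The Width}

\begin{lemma}[Width]\label{width}
Let $f(x)>0$ satisfy $x|f'|+x^2|f''|\leq4\nu^2f$. If $|Y|^2\leq f(x)$ at the ends of a small finger and at time $t_0$, then $|Y|^2\leq2f(x)$ on the whole finger. In particular we may take $f$ to be any positive multiple of $x^{2k}$.
\end{lemma}

\begin{proof}
Put $b=(1+16\nu^2t/x^2)f$. For $x\geq R\sqrt{|t|}$ we have
$$f/2\leq b\leq f,\qquad b_t=16\nu^2f/x^2,\qquad |b_{xx}|\leq8\nu^2f/x^2.$$
So for small $x$,
\begin{equation}\label{BARRIER}
(\Box-C_U)\,b\geq f/x^2.
\end{equation}
Equation \ref{SUB} and the maximum principle give $|Y|^2\leq2b$.
\end{proof}

\subsection{The Speed}

A thin finger must retract quickly.

\begin{lemma}[Speed]\label{speed}
Suppose $|Y|\leq C_1x^k$ on a small finger, where $C_1\geq1$. Put $P(x)=x^{k+1}+C_1x^{2k}$. Then for $t\leq t_*$,
$$P(X(t))\geq X(t_*)^{k+1}+\frac{t_*-t}{16C_1}.$$
\end{lemma}

\begin{proof}
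Consider $f=x^{k+1}+|Y|^2/(2C_1)$. Its maximum at time $t$ lies between $X^{k+1}$ and $P(X)$. At the ends $f\leq P(X/2)<X^{k+1}$, so the maximum is interior. At a maximum point $f_s=0$, and hence
$$(k+1)x^k|x_s|\leq|Y||Y_s|/C_1\leq x^k|Y_s|.$$
Thus $2|x_s|\leq|Y_s|$, and $1\leq|x_s|+|y_s|\leq2|x_s|+|Y_s|\leq2|Y_s|$. Since $\Box x^{k+1}\leq0$, Equation \ref{SUB} gives
$$\Box f\leq\frac{-1/4+C_U|Y|^2}{2C_1}\leq-\frac1{16C_1}$$
at this point. So $\max f$ decreases at least at this rate.
\end{proof}

\subsection{The Boundary Layer}

Because the tip retracts quickly, it influences only a short part of each sheet. Define
$$E_{k,\mu}(x,X)=\exp\Big(-\mu\int_x^Xz^{-k}\,dz\Big),\qquad 0<x\leq X<1.$$
This decreases with $k$ and with $\mu$, and it is at most $\exp(-\mu(X-x)/X^k)$. When $x\leq X/2$ it is at most $\exp(-\mu2^{-k}x^{1-k})$, which vanishes faster than any power of $x$.

\begin{lemma}[Layer]\label{layer}
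Suppose $|Y|\leq C_1x^k$ on a small finger. Suppose that on one of its sheets $|Y|\leq Sx^\nu$ at the end $x=R\sqrt{|t|}$, and that at time $t_0$
$$|Y|\leq Sx^\nu+C_1x^kE_{k,\mu_0}(x,X(t_0)).$$
Then on this sheet, at all times,
$$|Y|\leq(2S+1)x^\nu+Cx^kE_{k,\mu}(x,X(t)).$$
The constants $C$ and $\mu>0$ do not depend on $S$.
\end{lemma}

\begin{proof}
Fix a time $t_*$. For $t\leq t_*$ define $Z(t)$ by
$$P(Z(t))=X(t_*)^{k+1}+\frac{t_*-t}{16C_1}.$$
The Speed Lemma says that $Z\leq X$. Also $Z'\leq-c_1Z^{-k}$, where $c_1$ depends only on $k$ and $C_1$. Choose $\mu\leq\mu_0$ with $0<3\mu\leq4^{-k}c_1$, and put
$$G=x^{2k}E_{k,\mu}(x,Z(t))^2,\qquad x\leq Z(t).$$
Since $k>1$, for small $x$ we have
$$G_t\geq2\mu c_1Z^{-2k}G,\qquad |G_{xx}|+C_UG\leq6\mu^2x^{-2k}G.$$
Hence $(\Box-C_U)G\geq0$ for $x\geq Z/2$. For $x\leq Z/2$ we have $(\Box-C_U)G\geq-6\mu^2E_{k,\mu}^2$, and this error vanishes faster than any power of $x$.

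Let $b$ be the barrier of Equation \ref{BARRIER} for $f=x^{2\nu}$. It absorbs the error, so
$$(4S^2+1)\,b+2C_1^2\,G$$
is a supersolution of $\Box-C_U$ on the part of the sheet where $R\sqrt{|t|}\leq x\leq Z(t)$. It dominates $|Y|^2$ at the end of the sheet and at time $t_0$ by hypothesis. It does so on $x=Z(t)$ because $G=x^{2k}$ there. So it dominates $|Y|^2$ throughout.

At time $t_*$ we have $X^{k+1}-Z^{k+1}=C_1Z^{2k}$, and so $\int_Z^Xz^{-k}dz\leq C_1$. Thus replacing $Z$ by $X$ costs only a constant factor. For $Z\leq x\leq X$ the claim follows from $|Y|\leq C_1x^k$.
\end{proof}

\section{The Grim Reaper Theorem}

\subsection{The Statement}

From now on we put $\beta=9/20$. What matters is that $4/9<\beta<1/2$.

Let $U$ and $\tilde U$ be models which satisfy Equation \ref{DIFF} with $a\neq0$, and let $\nu>k$. Consider a small finger in a closed curve. Suppose that its first and second sheets $u,\tilde u$ satisfy
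\begin{equation}\label{L1}
|u-U|+|\tilde u-\tilde U|\leq C_2x^\nu+C_2x^kE_{k,\mu}(x,X(t)),
\end{equation}
and that
\begin{equation}\label{L2}
X(t)\geq|t|^\beta,\qquad \int_{\gamma(t_0)}\sqrt{1+\kappa^2}\,ds\leq C_2.
\end{equation}
Put $W=|a|X^k$. To {\it magnify\/} the finger at time $t$, we move the point $(X(t),U(X(t),t))$ to the origin, dilate by $\pi/W(t)$, and apply a fixed orthogonal map of $y$-space which takes $a/|a|$ to the first basis vector $e_1$.

\begin{theorem}[Grim Reaper]\label{reaper}
Take a sequence of such fingers, with the same models and constants, and times $t_i$ such that $X(t_i)\to0$. Assume one of the following.
\begin{enumerate}
\item The flow, the tip and the initial time do not depend on $i$.
\item $X(t_0)\to0$, and the fingers magnified at their initial times converge to $\GR$.
\end{enumerate}
Then the fingers magnified at the times $t_i$ converge to $\GR$. All convergence is smooth on compact sets. In particular,
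\begin{equation}\label{LAW}
W(t_i)X'(t_i)\to-\pi.
\end{equation}
\end{theorem}

Equation \ref{LAW} follows from the convergence because $-X'$ is the curvature at the tip. It suffices to prove the convergence along a subsequence. We first assume that
\begin{equation}\label{LATE}
(t_i-t_0)/W(t_i)^2\to\infty.
\end{equation}
The remaining case is treated in \S4.5.

\subsection{The Liouville Lemma}

Apply the magnification at time $t_i$ to the whole finger, rescale time to match, and make $t_i$ the new time $0$. Call the resulting flow $\Gamma_i$, and let $\Xi_i(t)$ be the $x$-coordinate of its tip. Thus $\Xi_i(0)=0$. A {\it box\/} is a region $|x|\leq r$, $-r^2\leq t\leq0$.

In the original coordinates a fixed box has width $O(W)$ and duration $O(W^2)$. Across it $U$ varies by $o(W)$, because $U_x\to0$. Also $\tilde U-U=aX(t_i)^k+o(W)$ there, because $|t|/X^2\to0$. Equation \ref{L1} gives $|y-U|\leq C_1x^k$ on the finger, so the Speed Lemma applies. We conclude that on each fixed box, as $i\to\infty$,
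\begin{equation}\label{G1}
\Xi_i(t)\geq c|t|-C,
\end{equation}
and the two sheets of $\Gamma_i$ satisfy
\begin{equation}\label{G2}
|u|+|\tilde u-\pi e_1|\leq Ce^{c(x-\Xi_i(t))}+o(1).
\end{equation}
The constants do not depend on the box.

Call a sequence of functions $\phi_i$ on $\Gamma_i$ {\it bounded\/} if there is one constant which, on each box, bounds $|\phi_i|$ for all large $i$. For example, $y$ is bounded.

\begin{lemma}[Liouville]\label{liou}
Let $\phi_i$ be a bounded sequence of caloric functions. After passing to a subsequence, there are constants $A$ and $B$ such that $\phi_i-A-By_1\to0$ uniformly on every box.
\end{lemma}

\begin{proof}
Fix a large $r$, and then let $i$ be large. By Equation \ref{G1}, both sheets are graphs over the cylinder of radius $cr^2/2$ based at $(0,-r^2)$. Their heights are bounded. The Gradient Lemma and the interior estimate for $\phi_t=q\phi_{xx}$ give $|\partial_x\phi_i|\leq C/r^2$ at time $-r^2$, for $|x|\leq r^{3/2}$. So on each of these two arcs $\phi_i$ is within $Cr^{-1/2}$ of a constant.

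By Equation \ref{G2}, the function $y_1$ is within $r^{-1/2}$ of $0$ on the first arc and of $\pi$ on the second. So there are numbers $A_{i,r}$ and $B_{i,r}$, bounded independently of $i$ and $r$, such that $\psi=\phi_i-A_{i,r}-B_{i,r}y_1$ is $O(r^{-1/2})$ on both arcs.

The function $\psi$ is bounded and caloric, and $\Box(x^2+2t)\geq0$. The maximum principle on the part of $\Gamma_i$ with $|x|\leq r^{3/2}$ and $-r^2\leq t\leq0$ gives
$$|\psi|\leq Cr^{-1/2}+C\,\frac{x^2+2(t+r^2)}{r^3}.$$
Hence $|\psi|\leq Cr^{-1/2}$ on the box of size $r$. Now let $r\to\infty$ slowly with $i$, and pass to a subsequence along which the coefficients converge.
\end{proof}

\subsection{The Curvature Bound}

So far we know nothing about the curvature near the tip. The next lemma converts the Liouville Lemma into a curvature estimate.

\begin{lemma}\label{theta}
There is a bounded sequence of caloric functions $\Theta_i$ on $\Gamma_i$ with $\partial_s\Theta_i\geq\kappa$.
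\end{lemma}

\begin{proof}
We work on the original closed curve. Solve the linear equation $\Box g=\kappa^2g$ with $g=\sqrt{1+\kappa^2}$ at time $t_0$. By Equation \ref{EVOL} and the maximum principle, $g\geq\kappa$. Also $\int g\,ds$ is constant in time, and the form $g\,ds+g_s\,dt$ is closed. On the universal cover of the curve this form has a primitive $\Theta$. Then $\Theta$ is caloric and $\Theta_s=g$. At each time $\Theta$ oscillates by at most $C_2$ over one circuit of the curve. These properties are scale invariant.

It remains to see that $\Theta$ does not drift in time. Put $r=X(t_i)/4$. At all times up to $t_i$ the arc containing the first sheet is a graph over $|x-2r|\leq r$, as long as $R\sqrt{|t|}\leq r$. Let $[t',t_i]$ be an interval of such times, of length at most $r^2/4$. Normalize $\Theta$ so that its maximum on this graph at time $t'$ is $0$, and let $M$ be its maximum on the graph during $[t',t_i]$. By the maximum principle,
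$$\Theta\leq M\,\frac{(x-2r)^2+2(t-t')}{r^2}.$$
So $\Theta\leq M/2$ at $x=2r$, and hence $M\leq M/2+C_2$. The same argument applies to $-\Theta$. Thus $|\Theta|\leq C$ on the finger during $[t',t_i]$. We can take $t'=\max(t_0,t_i-cr^2)$. Since $r/W(t_i)\to\infty$, this interval eventually covers each box.
\end{proof}

Apply the Liouville Lemma to $\Theta_i$. For all arcs $I$ of $\Gamma_i$ in a fixed box we get, uniformly,
\begin{equation}\label{TURN}
\int_I\kappa\,ds\leq|B|\,{\rm length}(I)+o(1).
\end{equation}

It follows that $\kappa$ is bounded on each box, independently of $i$. Otherwise we select points of almost maximal curvature in a larger box in the usual way, and dilate so that the curvature there is $1$. The local derivative estimates give a smooth limit arc with a point of curvature $1$. But Equation \ref{TURN} says that this arc has total curvature $0$.

So all derivatives of the curvature are bounded on boxes. Equation \ref{TURN} then gives $\kappa\leq|B|+o(1)$ on each box. In particular the tip moves with speed at most $|B|+1$ while it is in a given box, and so $\Xi_i$ is bounded on bounded time intervals. The length of $\Gamma_i(t)$ in a box is bounded too, because its diameter and total curvature are. Hence a subsequence of $\Gamma_i$ converges smoothly to a complete connected flow $\Gamma$, defined for all $t\leq0$.

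\subsection{The Limit}

Apply the Liouville Lemma to $y_2,\dots,y_{n-1}$. By Equation \ref{G2} these functions tend to $0$ along both ends of $\Gamma$, while $y_1$ tends to $0$ and to $\pi$. So they vanish, and $\Gamma$ is planar.

On $\Gamma$ we have $x_s\geq0$ before the tip and $x_s\leq0$ after it, and $x\to-\infty$ at both ends. By the strong maximum principle $x_s$ vanishes only at the tip. So $\Gamma$ consists of two graphs, and it has a tangent angle $\theta$ with $|\theta|\leq3\pi/2$. The constant sequence $\Gamma$ satisfies Equations \ref{G1} and \ref{G2}, which is all that the Liouville Lemma used. Hence $\theta=A'+B'y_1$ for some constants, and
$$\partial_sy_1=\sin(A'+B'y_1).$$
Since $y_1$ runs from $0$ to $\pi$, these are consecutive zeros of the right side, which is positive between them. Since $x_s>0$ on the first sheet, we get $\theta=y_1$ modulo $2\pi$. Thus $dx/dy_1=\cot y_1$. The tip of $\Gamma(0)$ has $x=0$, so $\Gamma(0)=\GR$.

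\subsection{Early Times}

If no subsequence satisfies Equation \ref{LATE}, then we are in the second case of the theorem and $(t_i-t_0)/W(t_0)^2$ is bounded. This time we magnify at $t_0$. We get flows on bounded time intervals $[0,T_i]$ whose initial curves converge to $\GR$. The functions $y$ and $\Theta_i$ are bounded, for the same reasons as before.

In place of the Liouville Lemma we use a simpler fact. If a bounded sequence of caloric functions tends to $0$ on compact sets at time $0$, then it does so uniformly for $0\leq t\leq T_i$. To see this, compare with $o(1)+C(x^2+2t)/r^2$ on $|x|\leq r$.

On $\GR$ we have $\kappa=\partial_sy_1$. So the fact applies to $\Theta_i-y_1$, after we subtract constants. This gives Equation \ref{TURN} with $B=1$. The argument of \S4.3 then gives a smooth complete limit; the derivative estimates hold up to time $0$ because the initial curves converge smoothly. Applying the fact to $y_2,\dots,y_{n-1}$, and then to $\theta-y_1$ on the limit, we see that the limit is planar with $\theta=y_1$. So it is the Grim Reaper moving along the $x$-axis.

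In particular $X(t_0)-X(t_i)=O(W(t_0))$ and $W(t_i)/W(t_0)\to1$. So the magnification at $t_i$ differs from the one at $t_0$, in the limit, only by the translation which returns the tip to $x=0$. This completes the proof of the Grim Reaper Theorem.

\section{The Core}

\subsection{Hermite Coefficients}

In this section we consider a zigzag on $[t_0,t_1]$ such that
\begin{equation}\label{Z1}
|y|\leq C_0\rho^{5/4},\qquad X_j(t)\geq4|t|^\beta,
\end{equation}
and such that at time $t_0$ every sheet satisfies
\begin{equation}\label{Z2}
|\partial_x^lu|\leq C_0\rho^{5/4-l}\qquad\text{for }l\leq4,\quad|x|\leq3|t_0|^\beta.
\end{equation}
We assume that all the $X_j(t_0)$ are small. The {\it core\/} is the region $|x|\leq2|t|^\beta$. The Gradient Lemma, on cylinders of radius $\rho/4$, gives $|\partial_x^lu|\leq C\rho^{5/4-l}$ in the core for $l\leq3$.

Fix a sheet $u$, a model $U$, and a number $\nu>1$ which is not an integer. The difference $v=u-U$ satisfies
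\begin{equation}\label{LIN}
v_t=qv_{xx}+Bv_x,\qquad|q-1|\leq C\rho^{1/2},\qquad|B|\leq C
\end{equation}
in the core. The coefficients have bounded H\"older norms at the scale $\rho$. Suppose that in the core
\begin{equation}\label{ABOUND}
|v|\leq A\rho^\nu\ \text{ at all times},\qquad|\partial_x^lv|\leq A\rho^{\nu-l}\ \text{ at time $t_0$, for }l\leq3.
\end{equation}
Then the Schauder estimates give
\begin{equation}\label{SCHAUDER}
|v_x|\leq CA\rho^{\nu-1},\qquad|v_t-v_{xx}|\leq CA\rho^{\nu-3/2}\qquad\text{for }|x|\leq|t|^\beta.
\end{equation}

Let $\chi$ be an even cutoff function, supported in $[-1,1]$ and equal to $1$ on $[-1/2,1/2]$. Define
$$\tau=\log\frac1{|t|},\qquad z=\frac x{\sqrt{|t|}},\qquad V(z,\tau)=|t|^{-\nu/2}\chi(x/|t|^\beta)\,v(x,t).$$
Let $\|\cdot\|$ be the norm of $L^2(e^{-z^2/4}dz)$. We have
\begin{equation}\label{RESC}
V_\tau=V_{zz}-\frac z2V_z+\frac\nu2V+F,\qquad\|F\|\leq CA|t|^{1/4}.
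\end{equation}
Indeed, by Equation \ref{SCHAUDER} the term $v_t-v_{xx}$ contributes at most $CA|t|^{1/4}(1+|z|)^\nu$ to $|F|$. The terms containing derivatives of $\chi$ are at most $CA(1+|z|)^\nu$. They are supported in $|z|\geq|t|^{-1/20}/2$, where the weight is smaller than any power of $|t|$.

Expand $V=\sum_l\xi_l(\tau)\,h_l(z,-1)$. The polynomial $h_l(z,-1)$ is an eigenfunction of the operator in Equation \ref{RESC}, with eigenvalue $(\nu-l)/2$. So for each $l$,
\begin{equation}\label{ODE}
\frac{d\xi_l}{d\tau}=\frac{\nu-l}2\,\xi_l+O(A|t|^{1/4}).
\end{equation}
We write $\xi=(\xi_l)_{l<\nu}$ for the vector of growing coefficients.

\subsection{The Core Lemma}

The growing coefficients control the whole sheet.

\begin{lemma}[Core]\label{core}
Let $\nu>5/4$. Suppose that at time $t_0$ we have $|\partial_x^lv|\leq A_0\rho^{\nu-l}$ in the core for $l\leq3$, and
$$|v|\leq A_0\rho^\nu+C_0|x|^{5/4}E_{5/4,\mu_0}(|x|,X)$$
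on the rest of the sheet, where $X$ refers to the tip on the same side as $x$. Then in the core
$$|v|\leq C\Big(1+A_0+\sup_{[t_0,t_1]}|\xi|\Big)\rho^\nu.$$
The constant $C$, and the required smallness of the $X_j(t_0)$, depend only on $U,\nu,C_0,\mu_0$.
\end{lemma}

\begin{proof}
Let $A\geq A_0$ be the least constant for which Equation \ref{ABOUND} holds. The eigenvalues with $l>\nu$ are negative, and $|t|^{1/4}$ is integrable in $\tau$. So Equation \ref{RESC} gives
$$\|V\|\leq CM,\qquad M=A_0+\sup|\xi|+A|t_0|^{1/4}.$$
On $|z|\leq2R$ the cutoff equals $1$ and $v$ solves Equation \ref{LIN}. The local estimate of the supremum by the $L^2$ norm and the initial data gives $|v|\leq CM\rho^\nu$ for $|z|\leq R$.

Now apply the Layer Lemma, with $k=5/4$ and $S=CM$, to the two fingers which meet our sheet. Its hypothesis on the width follows from Equation \ref{Z1}. In the core $|x|\leq X/2$, so the exponential term is less than $|x|^\nu$. Hence $A\leq C(1+M)$. When $|t_0|$ is small we can absorb the term $A|t_0|^{1/4}$ on the left.
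\end{proof}

\section{The Realization Theorem}

\subsection{The Initial Curves}

Fix a pattern and $N\geq\max k_j$. Put $\nu=N+1/2$, and choose models $U_j$ by the Model Lemma. For a zigzag, let $\xi^j$ be the vector of growing coefficients of $u_j-U_j$, and define
$$\alpha_j=\frac{|a_j|X_j^{k_j+1}}{(k_j+1)\pi|t|}-1.$$
We call $(\xi^j,\alpha_j)_{j=1}^m$ the {\it state\/} of the zigzag. Let $D$ be the set of states with
$$|\xi^j|\leq1,\qquad|\alpha_j|\leq1/2\qquad\text{for all }j.$$
This is a compact convex body in a finite dimensional space.

Given $t_0$ near $0$ and a point of $D$, we build a curve which has this state at time $t_0$. The numbers $\alpha_j$ determine $X_j$ and $W_j$. Let $\zeta$ be a cutoff function which is $0$ on $(-\infty,1/2]$ and $1$ on $[3/4,\infty)$. Put
$$\varphi_j(x)=\frac1\pi\,\zeta\Big(\frac{\sigma_jx}{X_j}\Big)\arcsin\exp\Big(\frac{\pi(\sigma_jx-X_j)}{W_j}\Big).$$
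For $x$ between $\sigma_{j-1}X_{j-1}$ and $\sigma_jX_j$, and $t=t_0$, define
\begin{equation}\label{INIT}
\begin{split}
u_j=U_j&+\varphi_j\,(U_{j+1}-U_j)+\varphi_{j-1}\,(U_{j-1}-U_j)\\
&+\chi(x/|t_0|^\beta)\sum_{l\leq N}\eta^j_l\,|t_0|^{(\nu-l)/2}h_l.
\end{split}
\end{equation}
Since $X_j\geq c|t_0|^{1/3}$, the functions $\varphi_j$ vanish for $|x|\leq3|t_0|^\beta$. So $\xi^j$ is a linear function of $\eta^j$, and this linear map tends to the identity as $t_0\to0$. We choose $\eta^j$ to produce the given $\xi^j$.

Near tip $j$, the sheets $j$ and $j+1$ together form the arc
$$\sigma_jx=X_j+\frac{W_j}\pi\log\sin\pi\lambda,\qquad y=U_j+\lambda\,(U_{j+1}-U_j),$$
with parameter $\lambda$ near $1/2$. So Equation \ref{INIT} defines a smooth closed immersed curve, which depends continuously on the state. The same formula shows that the magnified fingers converge to $\GR$ as $t_0\to0$, uniformly over $D$.

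The following bounds also hold with constants independent of $t_0$ and of the state. Equation \ref{Z2} holds, and $|\partial_x^l(u_j-U_j)|\leq C\rho^{\nu-l}$ in the core for $l\leq3$. On the side of tip $i\in\{j-1,j\}$ we have
\begin{equation}\label{INITLAYER}
|u_j-U_j|\leq C\rho^\nu+C|x|^{k_i}E_{k_i,\mu_0}(|x|,X_i),\qquad\mu_0=\min_i\frac\pi{2^{k_i}|a_i|}.
\end{equation}
This implies the same bound with $5/4$ in place of $k_i$. Finally, for $|x|\leq X_i-W_i$ we have $|\partial_x^2u_j|\leq C+CW_i^{-1}e^{-\pi(X_i-|x|)/W_i}$. Together with the convergence near the tips, this bounds $\int\sqrt{1+\kappa^2}\,ds$.

\subsection{The Estimates}

Run the flow from one of these curves. Call an interval $[t_0,t_1]$ with $t_1<0$ {\it good\/} if, throughout the interval, the flow is a smooth zigzag with $m$ tips, $|y|\leq\rho^{5/4}$, and the state lies in $D$. Below, $o(1)$ denotes a quantity which tends to $0$ with $t_0$, uniformly over all initial states and good intervals.

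\begin{lemma}\label{good}
If $|t_0|$ is small, then on every good interval Equation \ref{SHEET} holds with uniform constants, the magnified fingers are $o(1)$-close to $\GR$ on compact sets, and
\begin{equation}\label{EXIT}
\frac{d\xi_l^j}{d\tau}=\frac{\nu-l}2\,\xi_l^j+o(1),\qquad\frac{d\alpha_j}{d\tau}=\alpha_j+o(1).
\end{equation}
\end{lemma}

\begin{proof}
Equation \ref{Z1} holds on a good interval. The Core Lemma gives $|u_j-U_j|\leq C\rho^\nu$ in the core. Now Equation \ref{ODE} gives the first formula in Equation \ref{EXIT}.

By Equation \ref{DIFF}, we have $|y-U_j|\leq C|x|^{k_j}$ at both ends of finger $j$. The same holds at time $t_0$. By the Width Lemma it holds on the whole finger, and then it also holds for $|y-U_{j+1}|$. Apply the Layer Lemma with $k=k_j$ to each of the two sheets, using Equation \ref{INITLAYER}. We get Equation \ref{L1}, and hence Equation \ref{SHEET}.

The second case of the Grim Reaper Theorem now applies to every sequence of good intervals with $t_0\to0$, and to all times in them. So the magnified fingers converge uniformly. By Equation \ref{LAW},
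$$\frac{d\alpha_j}{d\tau}=\alpha_j+1+\frac{W_jX_j'}\pi=\alpha_j+o(1).$$
\end{proof}

Fix $t_0$ close enough to $0$. For a given initial state, let $t_e\leq0$ be the supremum of the right endpoints of good intervals.

\begin{lemma}\label{cont}
If $t_e<0$ then the flow is a smooth zigzag with $|y|<\rho^{5/4}$ until some time after $t_e$, and its state at time $t_e$ lies on $\partial D$.
\end{lemma}

\begin{proof}
The initial curve is a smooth zigzag with $|y|\leq C\rho^2$, so the claim is clear if $t_e=t_0$. Otherwise, the widths $W_i$ are bounded below on $[t_0,t_e)$. Lemma \ref{good} controls the part of finger $i$ where $|x|\geq X_i-2W_i$. On this part the curvature is bounded, and $x$ has one uniformly nondegenerate critical point. It also bounds the slopes of the sheets at $|x|=X_i-W_i$.

The maximum principle for the components of $u_x$ then bounds the slope on the rest of each sheet. Interior estimates bound the curvature there as $t\to t_e$. So the flow extends smoothly past $t_e$, and it remains a zigzag for a while. Equation \ref{SHEET} gives $|y|\leq C\rho^2<\rho^{5/4}$ up to time $t_e$. The only condition which can fail just after $t_e$ is that the state lie in $D$.
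\end{proof}

\subsection{The End of the Proof}

Suppose that $t_e<0$ for every initial state. Since $(\nu-l)/2\geq1/4$ for $l\leq N$, Equation \ref{EXIT} shows that $|\xi^j|$ has positive derivative when it equals $1$, and that $|\alpha_j|$ has positive derivative when it equals $1/2$. So the state leaves $D$ transversally the first time it touches $\partial D$.

By Lemma \ref{cont} and the continuous dependence of the flow on its initial curve, $t_e$ is a continuous function of the initial state. It equals $t_0$ on $\partial D$. The map which sends the initial state to the state at time $t_e$ is therefore a retraction of $D$ onto $\partial D$. By Brouwer's theorem there is no such map.

So $t_e=0$ for some initial state. This flow satisfies Equation \ref{SHEET} on $[t_0,0)$, and $X_j\to0$ because $\alpha_j$ is bounded. The first case of the Grim Reaper Theorem gives the convergence at the tips. Equation \ref{LAW} says that
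$$\frac d{dt}X_j^{k_j+1}\to-\frac{(k_j+1)\pi}{|a_j|}.$$
Integrating from $t$ to $0$ gives Equation \ref{TIP}. This proves the Realization Theorem.

\subsection{Tangles}

The same construction makes a tangle disappear while the rest of the curve survives.

\begin{theorem}[Tangle]
Let $m\geq2$. Let $p_1,\dots,p_m$ be formal series without constant or linear terms, with $p_{j+1}\neq p_j$ for $1\leq j<m$, and let $N\geq\max k_j$. There is a closed curve whose flow contains an arc with $m$ sheets and $m-1$ tips, with the three properties in the definition of following a pattern. The free ends of sheets $1$ and $m$ extend to a fixed distance $|x|=r$, and on these ends Equation \ref{SHEET} holds without the exponential term. The rest of the curve has bounded curvature up to time $0$.
\end{theorem}

\begin{proof}
Fix a small $r>0$. Use Equation \ref{INIT} without the terms $\varphi_0$ and $\varphi_m$, and let sheets $1$ and $m$ run along their models to $|x|=2r$. Close the curve with an immersed arc which converges smoothly as $t_0\to0$. In the definition of a good interval, impose the conditions only on the arc which contains the tips and ends at $|x|=r$.

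Let the {\it outer arc\/} be the arc between the two points $|x|=r/2$ on the free ends which does not contain the tips. On a good interval, the Gradient Lemma bounds $\kappa$ at these two points in terms of $r$. Since $\Box\kappa\leq\kappa^3$, the curvature of the outer arc stays uniformly bounded when $|t_0|$ is small. So this arc stays $o(1)$-close in $C^1$ to its initial position. In particular the free ends remain graphs near $|x|=r$, and $|u_j-U_j|\leq r^\nu$ there.

On a free end we replace the Layer Lemma by a direct comparison with the barrier $b$ of Equation \ref{BARRIER}, for $f=(S+1)^2x^{2\nu}$, on $R\sqrt{|t|}\leq|x|\leq r$. This gives $|u_j-U_j|\leq2(S+1)|x|^\nu$. With this replacement the proofs of the Core Lemma and of \S6.2 and \S6.3 apply as they stand.
\end{proof}

\section{The Classification Theorem}

In this section $\gamma$ shrinks to the origin and satisfies Equation \ref{FLAT}. Let $\epsilon(t)$ be the supremum of $|y|/\rho$ over all times from $t$ on. Then $\epsilon=o(1/\log\tau)$. All statements are for $t$ close to $0$.

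\subsection{Locating the Tips}

The function $|\gamma|^2+2t$ is caloric and tends to $0$, so $\max|\gamma|^2\geq2|t|$. Hence $x$ is not identically $0$. By the Sturmian theorem \cite{A1}, the number of zeros of $x_s$ is finite and nonincreasing, and it drops whenever there is a multiple zero. So eventually $x$ has a fixed number $m$ of critical points, all nondegenerate. The local maxima decrease to $0$ and the local minima increase to $0$. Thus the flow is a zigzag.

\begin{lemma}\label{far}
Each tip satisfies $X_j^2\geq|t|/(16\epsilon)$.
\end{lemma}

\begin{proof}
We first show that $X_j/\sqrt{|t|}\to\infty$. Put $\hat\gamma=\gamma/\sqrt{|t|}$. Huisken's monotonicity formula \cite{H} says that $\int e^{-|\hat\gamma|^2/4}ds$ decreases in $\tau$ at the rate $\int|\hat\gamma_{ss}+\hat\gamma^\perp/2|^2e^{-|\hat\gamma|^2/4}ds$. So each unit interval of $\tau$ contains a time at which $\int\hat\kappa^2ds$ is uniformly bounded on every fixed ball. At these times the unit tangent is uniformly H\"older continuous on such a ball. At a tip $|y_s|=1$. So a tip in the ball would force the $y$-coordinate of $\hat\gamma$ to vary there by a definite amount, contrary to $\epsilon\to0$. Thus $X_j/\sqrt{|t|}\to\infty$ along these times. Since $X_j$ is monotone, this holds along all times.

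Fix $t$, and put $X=X_j(t)$ and $w=2\epsilon(t)X$. Say $\sigma_j=1$. From time $t$ on we have $|y|\leq w$ on the arc through tip $j$ where $x\geq0$. If $w\geq\sqrt{|t|}$ the lemma is clear. Otherwise, during $[t,t/2]$ the function $f=x+|y|^2/(2w)$ has its maximum in the interior of the arc. At a maximum point $|x_s|\leq|y_s|$, so $\Box f=-|y_s|^2/w\leq-1/(2w)$. Hence $2X\geq X+w/2\geq|t|/(4w)$, which is the claim.
\end{proof}

\subsection{The Gap Lemma}

\begin{lemma}[Gap]\label{gap}
We have $|y|\leq C\rho^{5/4}$ and $X_j\geq c|t|^{4/9}$.
\end{lemma}

\begin{proof}
We use one argument twice, first with $\omega=\tau^{-3}$ and then with $\omega=|t|^{1/8}$. Define $L>0$ by $e^{L^2/16}=1/\omega$. The argument requires
\begin{equation}\label{ROOM}
X_j\geq2L\sqrt{|t|}\qquad\text{for all }j.
\end{equation}
In the first case $L^2=48\log\tau$, so this follows from Lemma \ref{far} and Equation \ref{FLAT}. We use fingers with $\nu=2$ and $R=28$.

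On a sheet, for $|x|\leq L\sqrt{|t|}$, the Gradient Lemma gives $u_x=o(1)$ and $\kappa=o(|t|^{-1/2})$. By Equation \ref{EVOL}, the function $|t|^{1/4}\kappa$ is a subsolution of $\Box$ there, wherever it is positive. The function
$$\Psi=|t|^{-1/8}\exp\frac{x^2}{16|t|}$$
satisfies $\Psi_t\geq\Psi_{xx}\geq0$, and $\omega|t|^{-1/8}$ is nondecreasing. So $\omega|t|^{-1/8}\Psi$ is a supersolution. It equals $|t|^{-1/4}$ on $|x|=L\sqrt{|t|}$. Hence a multiple of it dominates $|t|^{1/4}\kappa$, and
$$|u_t|+|u_{xx}|\leq C\omega|t|^{-1/2}\qquad\text{for }|x|\leq R\sqrt{|t|}.$$

Thus $u$ is within $C\omega\sqrt{|t|}$ of an affine function in this region, and it moves by at most $C\omega\sqrt{|t|}$ during $[t,t/2]$. So $u_x(0,\cdot)$ changes by at most $C\omega$ during $[t,t/2]$. Both $u(0,t)$ and $u_x(0,t)$ tend to $0$. Summing over dyadic intervals of time, we get
$$|u|\leq C\sqrt{|t|}\int_\tau^\infty\omega\,d\tau'\qquad\text{for }|x|\leq R\sqrt{|t|}.$$

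In the first case, apply the Width Lemma with $U=0$ and $f=Cx^2|\log x|^{-4}$. Since $|x|\leq C|t|^\delta$, we find that $\epsilon\leq C\tau^{-2}$. By Lemma \ref{far}, Equation \ref{ROOM} now holds in the second case, where $L^2=2\tau$. This time the Width Lemma with $f=Cx^{5/2}$ gives $|y|\leq C\rho^{5/4}$. The Speed Lemma with $k=5/4$ and $t_*\to0$ gives $X_j^{9/4}\geq c|t|$.
\end{proof}

So Equation \ref{Z1} holds. By the Gradient Lemma, Equation \ref{Z2} holds at every late time $t_0$, with a fixed constant. Hence \S5 applies.

\subsection{The Taylor Series}

\begin{lemma}\label{taylor}
Each sheet $u$ has a formal series $p$, without constant or linear term, with the following property. If $N\geq2$ and $U$ is a model which agrees with $p$ through degree $N$ at time $0$, then $|u-U|\leq C\rho^{N+1/2}$ in the core.
\end{lemma}

\begin{proof}
We find models with $|u-U|\leq C\rho^\nu$ in the core for
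$$\nu=\tfrac76,\ \tfrac32,\ \tfrac{11}6,\ \tfrac{13}6,\ \tfrac52,\dots$$
For $\nu=7/6$ take $U=0$. Suppose we have a model for $\nu$, and put $\nu'=\nu+1/3$. The vectors $c_l=|t|^{(\nu-l)/2}\xi_l$ are the coefficients of $\chi(x/|t|^\beta)(u-U)$ in the basis $h_l(x,t)$. Equation \ref{ODE} says that $dc_l/d\tau=O(|t|^{(\nu+1/2-l)/2})$. So for $l<\nu'$,
$$c_l=c_l^*+O(|t|^{(\nu'-l)/2})$$
for some constant vectors $c_l^*$. For $l<\nu$ we have $c_l^*=0$, because $\xi_l$ is bounded.

If there is an integer $d$ between $\nu$ and $\nu'$, then $d\geq2$, and the Model Lemma lets us replace $U$ by a model of the form $U+c_d^*h_d+O(\rho^{d+1})$. After this change $c_l=O(|t|^{(\nu'-l)/2})$ for all $l<\nu'$. In other words, the growing coefficients for the exponent $\nu'$ are bounded. Choose $t_0$ as the Core Lemma requires. Its hypotheses at $t_0$ hold for some finite $A_0$. Letting $t_1\to0$, we get $|u-U|\leq C\rho^{\nu'}$ in the core.

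Once $\nu$ has passed $d$, the coefficient of $x^d$ in $U(x,0)$ no longer changes. These coefficients define $p$.
\end{proof}

Let $p_j$ be the series of sheet $j$. Suppose that $p_{j+1}-p_j$ is divisible by $x^k$. Take $N\geq k$ and corresponding models $U_j$ and $U_{j+1}$. Lemma \ref{taylor} and Equation \ref{DIFF} give $|y-U_j|\leq C|x|^k$ at the ends of finger $j$. The Width Lemma extends this bound to the finger. The Speed Lemma then gives $X_j\geq c|t|^{1/(k+1)}$. By the diameter bound in Equation \ref{FLAT}, we have $k+1\leq1/\delta$. So $p_{j+1}\neq p_j$, and the series form a pattern.

Now take $k=k_j$ and any $N\geq\max k_j$. Start at a time late enough for the finger to be small, and apply the Layer Lemma to both sheets with a large $S$. This gives Equations \ref{L1} and \ref{SHEET}. The first case of the Grim Reaper Theorem gives the convergence at the tips, and Equation \ref{TIP} follows as in \S6.3. This proves the Classification Theorem.

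\section{The Knot Theorem}

\subsection{Bowties}

We first prove Corollary \ref{bow}. Fix a large number $\Lambda$. The {\it cap\/} at tip $i$ is the part of finger $i$ where $|x|\geq X_i-\Lambda W_i$. On the cap, the maximum of the curvature is $(1+o(1))\pi/W_i$.

Consider a point of an adjacent sheet with $X_i/2\leq\sigma_ix\leq X_i-\Lambda W_i$. On the cylinder of radius $\Lambda W_i/2$ based at this point, the sheet oscillates by at most $CW_i$, by Equation \ref{SHEET}. The Gradient Lemma gives $\kappa\leq C/(\Lambda^2W_i)$. Where $0\leq\sigma_ix\leq X_i/2$, the bound $|y|\leq C\rho^2$ and the Gradient Lemma give $\kappa\leq C$. Hence
$$\max\kappa=(1+o(1))\,\frac\pi{\min_iW_i}.$$
The rate in the corollary now follows from Equation \ref{TIP}.

Suppose that $p_j=b_jx^k$. Then $U_j=b_jx^k+o(|t|^{k/(k+1)})$ on sheet $j$. After the stretching, and outside the caps, sheet $j$ is within $o(1)+Ce^{-c\Lambda}$ of the graph of $b_jx^k$. A stretched cap is within $o(1)+Ce^{-c\Lambda}$ of the segment joining the ends of its two graphs. Letting $\Lambda\to\infty$ completes the proof.

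\medskip
\noindent{\bf Chains of Loops:\/} The chains in \cite{ADD} are required to be symmetric in both axes. For the planar pattern $(-x^k,x^k)$, the construction in the Model Lemma gives $U_1=-U_2$, with the parity of $k$ in $x$. Restrict $D$ to the states with $\alpha_1=\alpha_2$, $\xi^1=-\xi^2$, and $\xi^j_l=0$ when $l-k$ is odd. These give symmetric curves, and the flow preserves the symmetry. So the argument of \S6.3 works on this smaller convex body.

By Equation \ref{SCHAUDER}, $|t|^{-k/2}u_2$ converges in $C^1$ to $h_k(z,-1)$ on bounded sets of $z$. This polynomial has $k$ simple real zeros. By Equation \ref{SHEET} and the shape of the caps, $u_2$ has no other zeros between the tips. So the curve is a symmetric chain of $k+1$ loops at all late times, and it shrinks to a point.

\subsection{Choosing the Pattern}

Identify $\R^3$ with $\R\times\C$. Every link has a {\it grid diagram\/}; see P. Cromwell \cite{Cr}. This is a polygonal diagram whose edges are alternately horizontal and vertical, in which no two edges are collinear, and in which the vertical edge is on top at every crossing.

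List the vertices of a component in order as $b_1,\dots,b_m\in\C$, so that the edge $[b_j,b_{j+1}]$ is vertical when $j$ is even. We use the pattern
$$p_j=b_j\,(x^2+ix^3).$$
Here $k_j=2$ and $a_j=b_{j+1}-b_j$. Let $\gamma$ follow this pattern to order $3$. For a link, do this for each component separately. All the components shrink to the origin at time $0$.

Let $\Pi$ be the polygonal link whose components have the edges
$$[\sigma_{j-1}\ell_{j-1},\sigma_j\ell_j]\times\{b_j\},\qquad\{\sigma_j\ell_j\}\times[b_j,b_{j+1}].$$
The vertical edges of the diagram are lifted to $x>0$ and the horizontal ones to $x<0$. So $\Pi$ is embedded, and it has the link type of the diagram.

The cubic term in the pattern is there for a reason. Without it, all the sheets would meet to leading order at the two zeros of $h_2$. With it, they wind around one another instead. Put
$$H=h_2+ih_3.$$
For $t<0$ the polynomials $h_2$ and $h_3$ have no common zero. By homogeneity, $|H|\geq c\rho^3$ for $\rho\leq1$. Also $|H|\geq x^2/2$ when $|x|\geq2\sqrt{|t|}$. For each $t<0$ the map
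$$\Phi_t(x,y)=\Big(\frac x{|t|^{1/3}},\ \frac y{H(x,t)}\Big)$$
is an orientation preserving diffeomorphism of $\R\times\C$. So it preserves link types. We will compare $\Phi_t(\gamma(t))$ with $\Pi$.

\subsection{The Isotopy}

A model satisfies $U_t-U_{xx}=O(\rho^2)$. So its parts of weight $2$ and $3$ solve the heat equation, and $U_j=b_jH+O(\rho^4)$. Let $X$ and $W$ refer to the tip on the same side as $x$. Equation \ref{SHEET} gives
\begin{equation}\label{K1}
\Big|\frac{u_j}H-b_j\Big|\leq C\rho^{1/2}+C\frac{x^2}{|H|}\,e^{-c(X-|x|)/W}\leq o(1)+Ce^{-c(X-|x|)/W}.
\end{equation}
For the second inequality when $|x|\leq2\sqrt{|t|}$, note that $x^2/|H|\leq C|t|^{-1/2}$, while the exponential is at most $\exp(-c|t|^{-1/3})$.

On the cap at tip $j$ we have $H=(1+o(1))X_j^2$. The convergence to $\GR$ gives
\begin{equation}\label{K2}
\frac yH=b_j+\lambda\,(b_{j+1}-b_j)+o(1).
\end{equation}
Here $\lambda\in(0,1)$ is the parameter $y_1/\pi$ on $\GR$. The error is small in $C^1$ on compact sets of $\lambda$, because $W_j|H_x|/|H|\to0$ on the cap. By Equations \ref{TIP}, \ref{K1} and \ref{K2}, we can parametrize $\Phi_t(\gamma(t))$ by $\Pi$ so that it converges uniformly to the inclusion of $\Pi$. We use the parameter $\lambda$ on the middle half of each edge $\{\sigma_j\ell_j\}\times[b_j,b_{j+1}]$.

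Uniform convergence alone would allow small knots to hide near $\Pi$. We rule these out by monotonicity. Let $I_j\subset\Pi$ be the edge over $b_j$ together with the adjacent thirds of its two neighbors. Let $J_j$ be the middle half of the edge over $[b_j,b_{j+1}]$. The interiors of these arcs cover $\Pi$. Regard $\Pi$ as a union of smooth circles, by arc length. Let ${\cal K}_\epsilon$ be the set of smooth maps $\Pi\to\R\times\C$ such that
\begin{itemize}
\item the map is within $\epsilon$ of the inclusion;
\item on $I_j$, the function $\sigma_jx$ has positive derivative;
\item on $J_j$, the component of $y$ in the direction $a_j$ has positive derivative.
\end{itemize}

Two points with the same image are within $2\epsilon$ of each other. If $\epsilon$ is small they lie in a common arc $I_j$ or $J_j$, and so they coincide. Thus every member of ${\cal K}_\epsilon$ is an embedding. The set ${\cal K}_\epsilon$ is convex, so all its members are isotopic. One member is obtained from $\Pi$ by pushing the midpoint of each $J_j$ slightly in the direction of increasing $|x|$, and then rounding the corners. So all members have the link type of $\Pi$.

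The function $x$ is strictly monotone along each sheet of $\gamma(t)$, and the tips occur at $\lambda=1/2+o(1)$, outside the arcs $I_j$. This gives the second condition. Equation \ref{K2} gives the third. Hence $\Phi_t(\gamma(t))\in{\cal K}_\epsilon$ for all $t$ close to $0$. Starting the flow at such a time, we have a link of the given type which stays embedded until it shrinks to the origin. This proves the Knot Theorem.

\begin{thebibliography}{99}

\bibitem{AL} Abresch, U., Langer, J.,
\textit{The normalized curve shortening flow and homothetic solutions}.
J. Differential Geom. 23 (1986) 175--196.

\bibitem{Alt} Altschuler, S.,
\textit{Singularities of the curve shrinking flow for space curves}.
J. Differential Geom. 34 (1991) 491--514.

\bibitem{A1} Angenent, S.,
\textit{The zero set of a solution of a parabolic equation}.
J. Reine Angew. Math. 390 (1988) 79--96.

\bibitem{A2} Angenent, S.,
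\textit{On the formation of singularities in the curve shortening flow}.
J. Differential Geom. 33 (1991) 601--633.

\bibitem{ADD} Angenent, S., Davis, E.P., DeCleene, E., Ellingson, P., Feng, Z., Gevorgyan, E., Lemmenes, A., Moon, A., Tommasi, T.J., Zhou, Y.,
\textit{Which shapes can appear in a curve shortening flow singularity?}
Nonlinearity 37 (2024) 125003.

\bibitem{ASS} Angenent, S., Sesum, N., Sun, Q.,
\textit{No hairs form under planar curve shortening flow}.
arXiv:2612.11679 (2026).

\bibitem{AV1} Angenent, S., Vel\'azquez, J.J.L.,
\textit{Asymptotic shape of cusp singularities in curve shortening}.
Duke Math. J. 77 (1995) 71--110.

\bibitem{AV2} Angenent, S., Vel\'azquez, J.J.L.,
\textit{Degenerate neckpinches in mean curvature flow}.
J. Reine Angew. Math. 482 (1997) 15--66.

\bibitem{AY} Angenent, S., You, Q.,
\textit{Ancient solutions to curve shortening with finite total curvature}.
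Trans. Amer. Math. Soc. 374 (2021) 863--880.

\bibitem{CS} Coiculescu, M.P., Schwartz, R.E.,
\textit{The affine shape of a figure 8 under the curve shortening flow}.
J. Differential Geom. 127 (2024) 945--968.

\bibitem{Cr} Cromwell, P.R.,
\textit{Embedding knots and links in an open book I: Basic properties}.
Topology Appl. 64 (1995) 37--58.

\bibitem{GH} Gage, M., Hamilton, R.S.,
\textit{The heat equation shrinking convex plane curves}.
J. Differential Geom. 23 (1986) 69--96.

\bibitem{G1} Grayson, M.A.,
\textit{The heat equation shrinks embedded plane curves to round points}.
J. Differential Geom. 26 (1987) 285--314.

\bibitem{G2} Grayson, M.A.,
\textit{The shape of a figure-eight under the curve shortening flow}.
Invent. Math. 96 (1989) 177--180.

\bibitem{H} Huisken, G.,
\textit{Asymptotic behavior for singularities of the mean curvature flow}.
J. Differential Geom. 31 (1990) 285--299.

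\bibitem{Kh} Khan, G.,
\textit{Curve shortening flow untwists twisted curves}.
arXiv:2612.26293 (2026).

\bibitem{Ko} Korevaar, N.,
\textit{An easy proof of the interior gradient bound for solutions to the prescribed mean curvature equation}.
Proc. Sympos. Pure Math. 45, Part 2 (1986) 81--89.

\bibitem{L} Lieberman, G.M.,
\textit{Second Order Parabolic Differential Equations}.
World Scientific (1996).

\bibitem{LSS} Lotay, J.D., Schulze, F., Sz\'ekelyhidi, G.,
\textit{Ancient solutions and translators of Lagrangian mean curvature flow}.
arXiv:2204.13836 (2022).

\bibitem{S} Sun, Q.,
\textit{Type II singularities in embedded space curve shortening}.
arXiv:2612.31052 (2026).

\end{thebibliography}
\end{document}
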